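# Supersingular curves of genus at most eight exist in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $g\le 8$ there is a smooth supersingular curve of genus $g$ over $\overline{\mathbb F}_p$. This was known for $g\le4$, and $8$ is the largest genus in which a dimension count predicts it. For odd $p$, every symmetric Newton polygon of dimension at most $8$ occurs for a smooth curve, and there are supersingular hyperelliptic curves of genus $4$. The proof smooths a chain of elliptic curves inside the supersingular locus and uses no computer calculation.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. A curve is *supersingular* if all Newton slopes of its Jacobian equal $1/2$. It is a well-known open problem whether smooth supersingular curves of a given genus $g$ exist in every characteristic (see [P1, BP1]).

The supersingular locus $\mathcal S_g\subset\mathcal A_g$ has codimension $c_g=g(g+1)/2-\lfloor g^2/4\rfloor$. Its expected dimension in $\mathcal M_g$ is $d_g=3g-3-c_g$, which is negative for all $g\ge 9$.

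| $g$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|
| $c_g$ | 4 | 6 | 9 | 12 | 16 | 20 | 25 |
| $d_g$ | 2 | 3 | 3 | 3 | 2 | 1 | −1 |

### Previous results

* Existence for every $p$ is due to Deuring for $g=1$, Serre for $g=2$, Oort [O1] for $g=3$, and Kudo–Harashita–Senda [KHS] for $g=4$. Pries [P2] gave a second proof for $g=4$.
* For $p=2$, every genus occurs, by van der Geer–van der Vlugt [GV].
* For $5\le g\le8$ and odd $p$, existence was known under congruence conditions or for primes within reach of computation. Booher–Pries treat $g=5$ for $p\equiv3\pmod 4$ [BP1]. They also show that abelian covers of the line with three branch points give examples for sets of primes of density $25/32$, $507/512$, $3/4$, $1023/1024$ when $g=5,6,7,8$ [BP2]. See also Li–Mantovan–Pries–Tang [LMPT], and Ohashi's computations in genus $5$ and $6$ [Oh].
* Pries [P2] proved that every symmetric Newton polygon of $p$-rank at least $g-4$ occurs on $\mathcal M_g$, for every $p$.

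### New results

**Theorem 1.** *For every prime $p$ and every $g\in\{5,6,7,8\}$ there is a smooth supersingular curve of genus $g$ over $k$. If $p$ is odd and $3\le g\le 8$, the supersingular locus of $\mathcal M_g$ has an irreducible component of dimension exactly $d_g$ whose generic point has $a$-number $1$.*

For a symmetric Newton polygon $\xi$ of dimension $g$ (height $2g$), let $c(\xi)$ be the codimension of its stratum in $\mathcal A_g$.

**Theorem 2.** *Let $p$ be odd and $g\ge3$. Every symmetric Newton polygon $\xi$ of dimension $g$ and $p$-rank at least $g-8$ occurs for a smooth curve over $k$, and its stratum in $\mathcal M_g$ has a component of codimension $c(\xi)$. In particular, all symmetric Newton polygons occur when $g\le8$.*

Oort conjectured that if $\xi_1$ and $\xi_2$ occur for smooth curves, then so does $\xi_1\oplus\xi_2$ [O4, Conjecture 8.5.7]. For odd $p$, Theorem 2 proves this whenever the sum has dimension $g$ and $p$-rank at least $g-8$.

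**Theorem 3.** *For every odd $p$ there is a positive-dimensional family of smooth supersingular hyperelliptic curves of genus $4$. For $2\le g\le 9$ there is a hyperelliptic curve of genus $g$ over $k$ with a connected étale double cover whose Prym variety is supersingular.*

We make no claim about supersingular curves of genus $g\ge9$. We also do not prove the finer conjecture of [BP1] that a genus $5$ example can be chosen with a free involution.

### The idea

The strategy loosely resembles Dragović and Gajić's integration of the Lagrange bitop [DG]. Their Lax matrix has entries that must vanish identically, which looks like an overdetermined condition. They satisfy it using an involution. Its Prym variety is a product of elliptic curves, and a whole translate of this flat subvariety lies in the theta divisor.

A similar pattern appears here in moduli, with a period matrix at a product of elliptic curves in place of the Lax matrix. Involutions of the product force entries to vanish, so that near a chain of elliptic curves the period matrix is tridiagonal to first order and pentadiagonal to second order. The supersingular locus contains a whole linear family of nilpotent matrices. We show that this family contains a tridiagonal matrix with nonzero subdiagonal and is transverse to the pentadiagonal matrices. The chain can then be smoothed inside it.

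The Prym splitting used in [DG] enters directly in Theorem 3. Triangular displays for supersingular abelian varieties appear in Harashita's work [Ha], and §5 is a characteristic $p$ version of classical expansions of period matrices [Fa].

By [GV], we may and do **assume from now on that $p$ is odd**.

## 2. Results used

**(F1)** The locus $\mathcal W_\xi\subset\mathcal A_g$ where the Newton polygon lies on or above $\xi$ is closed, of pure codimension
$$c(\xi)=\#\{(x,y)\in\mathbb Z^2:0<x\le g,\ 0\le y<\xi(x)\}$$
[O3, Theorem 4.1]. This number increases strictly when the polygon goes up. It is unchanged by adding an ordinary elliptic factor.

**(F2)** For an abelian scheme over an irreducible variety, the locus where the Newton polygon differs from the generic one is empty or of pure codimension $1$ [JO, Theorem 4.1].

**(F3)** The reduced locus $\mathcal S_g$ is smooth at points of $a$-number $1$ [O2, §3].

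**(F4)** We use Serre–Tate theory and displays in the following form ([O2, §§1–3], [Z]). Fix a supersingular elliptic curve $E/k$. Its Dieudonné module has a symplectic basis $e,e'$ with $Fe=e'$ and $Fe'=-pe$. Give $E^g$ the product polarization.

Let $A$ be a complete noetherian local $k$-algebra with residue field $k$. Let $S$ be a symmetric $g\times g$ matrix over the Witt ring $W(A)$ that maps to zero over $W(k)$. The display
$$\begin{pmatrix}S&-1\\1&0\end{pmatrix}$$
defines a principally polarized deformation of $E^g$ over $A$. At a geometric point $A\to\Omega$, its Dieudonné module is $W(\Omega)^g\oplus W(\Omega)^g$ with
$$F(x,y)=(Sx^\sigma-py^\sigma,\ x^\sigma),\tag{1}$$
where $\sigma$ is the Witt vector Frobenius. The $a$-number there is the corank of $S$ modulo $p$.

The universal deformation is obtained by taking $A$ to be $R=k[[\tau_{ij}:i\le j]]$, with $\tau_{ji}=\tau_{ij}$, and $S=([\tau_{ij}])$, the matrix of Teichmüller lifts.

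Thus any principally polarized deformation of $E^g$ over $A$ has a *period matrix*, the image of $\tau=(\tau_{ij})$ under $R\to A$. The display shows that a product of deformations has the corresponding block diagonal period matrix. It also shows that a signed permutation $\epsilon$ of the factors of $E^g$ acts by $\tau\mapsto\epsilon\tau\epsilon^t$.

## 3. Nilpotent band matrices

Put $K=\mathbb F_{p^2}$ and $\mathcal O=W(K)$, and write a bar for $\sigma$ on these rings. Let $h(u,v)=u^t\bar v$ be the standard Hermitian form, with standard basis $e_1,\dots,e_g$. Let $P_r\subset\operatorname{Sym}_g(K)$ be the space of symmetric matrices whose $(i,j)$ entry vanishes for $|i-j|>r$. Then $\dim P_1=2g-1$ and $\dim P_2=3g-3$.

### 3.1. A choice of basis

Choose a nonsquare $\delta\in\mathbb F_p$, and put
$$\theta=-1+\sqrt\delta,\qquad \nu=\theta\bar\theta=1-\delta\notin\{0,1\}.$$
For $3\le g\le8$, define $m_0,\dots,m_{g-1}$ by the table below, where $\rho\in\mathbb F_p$ is still to be chosen. Set $m_n=0$ for $n\ge g$. Since $m_n\in\mathbb F_p$ for even $n$, the matrix
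$$H_{ab}=\sigma^b(m_{a+b}),\qquad 0\le a,b\le g-1,$$
is Hermitian.

| $g$ | $m_0,\dots,m_{g-1}$ | leading principal minors $D_1,\dots,D_g$ of $H$ |
|---|---|---|
| 3 | $1,0,1$ | $1,\ 1,\ -1$ |
| 4 | $1,0,1,1$ | $1,\ 1,\ -2,\ 1$ |
| 5 | $1,1,0,1,1$ | $1,\ -1,\ -2,\ 2,\ 1$ |
| 6 | $1,-1,0,1,0,1$ | $1,\ -1,\ -1,\ 4,\ 1,\ -1$ |
| 7 | $\rho,0,1,1,-1,0,1$ | $\rho,\ \rho,\ -2\rho-1,\ 4-\rho,\ 4,\ \rho,\ -1$ |
| 8 | $\rho,\theta,0,\theta,-1,0,1,1$ | $\rho,\ -\nu,\ \nu(1-\rho),\ 4\nu-(\rho-\nu)(\nu-1),\ (\nu-1)(\rho+3),\ -4\nu,\ -(\rho+3),\ 1$ |

To check the last row, eliminate the block $\operatorname{diag}(-1,1)$ with indices $2,3$. With $\eta=\theta+1=-\bar\eta$, the Schur complement on the indices $0,1,4,5,6$ is
$$\begin{pmatrix}\rho-\nu&2\bar\theta&\eta&0&1\\2\theta&\nu-1&\eta&\eta&1\\\bar\eta&\bar\eta&0&1&0\\0&\bar\eta&1&1&0\\1&1&0&0&0\end{pmatrix},\qquad \eta\bar\eta=\nu-1.$$
Its leading minors of sizes $2,\dots,5$ are $-D_4,\dots,-D_7$.

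Choose $\rho$ so that all the $D_i$ are nonzero. For each $g$ at most four values are excluded, so this is possible for $p\ge5$. For $p=3$ we have $\nu=-1$, and $\rho=-1$ works in both rows.

Lift $H$ to a Hermitian matrix $\tilde H$ over $\mathcal O$ with $\tilde H_{ab}=0$ for $a+b\ge g$. Its leading minors are units, and the norm $\mathcal O^\times\to\mathbb Z_p^\times$ is surjective. Gram–Schmidt therefore gives a basis $\tilde v_0,\dots,\tilde v_{g-1}$ of $\mathcal O^g$ with
$$h(\tilde v_a,\tilde v_b)=\tilde H_{ab},\qquad\langle\tilde v_0,\dots,\tilde v_{i-1}\rangle=\langle e_1,\dots,e_i\rangle\quad(1\le i\le g).\tag{2}$$
Let $v_a\in K^g$ be the reduction of $\tilde v_a$, and put $v_a=0$ for $a\ge g$.

Let $\tilde V_a=\langle\tilde v_a,\dots,\tilde v_{g-1}\rangle$, with $\tilde V_g=0$, and define
$$\tilde N=\{S\in\operatorname{Sym}_g(\mathcal O):S\,\tilde V_a^\sigma\subset\tilde V_{a+1}\text{ for }0\le a<g\}.$$
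Write a symmetric matrix as $S=\sum s_{ab}\tilde v_a\tilde v_b^{\,t}$, with $(s_{ab})$ symmetric. Then $S\in\tilde N$ exactly when $(s_{ab})\tilde H$ is strictly lower triangular. Now $\tilde H_{ab}=0$ for $a+b>g-1$, and hence $(\tilde H^{-1})_{ab}=0$ for $a+b<g-1$. So the condition is equivalent to
$$s_{ab}=0\quad\text{for }a+b<g.$$
Thus $\tilde N$ is a direct summand of rank $\lfloor g^2/4\rfloor$. Its reduction $N\subset\operatorname{Sym}_g(K)$ has codimension $c_g$. By the same calculation, $N$ consists of the symmetric $S$ with $S\bar v_a\in\langle v_{a+1},v_{a+2},\dots\rangle$ for all $a$.

### 3.2. Transversality

**Proposition 4.** *Let $3\le g\le8$.*

1. *There is $T\in N\cap P_1$ with $T_{i,i+1}\ne0$ for all $i<g$.*
2. *$N+P_2=\operatorname{Sym}_g(K)$.*
3. *If $g\le4$, then $N\cap P_1=KT$ and $N+P_1=\operatorname{Sym}_g(K)$.*

*Proof.* A matrix $S$ is symmetric if and only if $h(S\bar v_a,v_b)=\bar v_b^{\,t}S\bar v_a$ is symmetric in $a,b$.

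(1) Define $T$ by $T\bar v_a=v_{a+1}$. Then $h(T\bar v_a,v_b)=\sigma^b(m_{a+b+1})$. This is symmetric in $a,b$, because either $a\equiv b\pmod 2$ or $m_{a+b+1}\in\mathbb F_p$. So $T\in N$. By (2), for $i<g$ the matrix $T$ maps $\langle e_1,\dots,e_i\rangle$ into $\langle e_1,\dots,e_{i+1}\rangle$, but not into itself. Together with symmetry, this proves (1).

(2) It suffices to show that $\dim(N\cap P_2)\le d_g$. If $S\in N\cap P_2$, then (2) gives $S\bar v_a\in\langle v_0,\dots,v_{a+2}\rangle$. Hence
$$S\bar v_a=\alpha_av_{a+1}+\beta_av_{a+2}.$$
So $S$ is determined by $\alpha_0,\dots,\alpha_{g-2}$ and $\beta_0,\dots,\beta_{g-3}$. Put $\beta_{g-2}=0$. For $a<b$ and $n=a+b\le g-2$, symmetry gives
$$\alpha_a\sigma^b(m_{n+1})+\beta_a\sigma^b(m_{n+2})=\alpha_b\sigma^a(m_{n+1})+\beta_b\sigma^a(m_{n+2}).$$
Call this equation $[ab]$. Except for $[01]$ when $g=8$, it reads
$$m_{n+1}(\alpha_a-\alpha_b)+m_{n+2}(\beta_a-\beta_b)=0.$$

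*Genus 3.* Equation $[01]$ gives $\alpha_1=\alpha_0$. So $\alpha_0,\beta_0$ determine $S$.

*Genus 4.* Equation $[02]$ gives $\alpha_2=\alpha_0$, and $[01]$ determines $\beta_1$. So $\alpha_0,\alpha_1,\beta_0$ determine $S$.

*Genus 5.* Equations $[03],[12],[01]$ give $\alpha_3=\alpha_0$, $\alpha_2=\alpha_1$, $\beta_1=\beta_0$. Then $[02]$ determines $\beta_2$. So $\alpha_0,\alpha_1,\beta_0$ determine $S$.

*Genus 6.* Equations $[01],[03],[12]$ make all the $\beta_a$ equal. Equations $[02],[04],[13]$ give $\alpha_2=\alpha_4=\alpha_0$ and $\alpha_3=\alpha_1$. So $\alpha_0,\alpha_1,\beta_0$ determine $S$.

*Genus 7.* Equations $[03],[12],[05],[14],[23]$ make all the $\alpha_a$ equal. Then $[01],[02],[04],[13]$ make $\beta_0,\dots,\beta_4$ equal. So $\alpha_0,\beta_0$ determine $S$.

*Genus 8.* The equations with $n=3$ and $n=6$ give
$$\alpha_0=\alpha_3=\alpha_6,\qquad\alpha_1=\alpha_2=\alpha_4=\alpha_5.$$
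Equations $[04],[14],[13]$ then give $\beta_0=\beta_4=\beta_1=\beta_3$. Equation $[01]$ is $\bar\theta\beta_0=\theta\beta_1$, so these four vanish. Now $[23]$ gives $\beta_2=\alpha_0-\alpha_2$, and $[02]$ becomes $(\theta+1)(\alpha_0-\alpha_2)=0$. Hence all the $\alpha_a$ are equal and $\beta_2=0$. Finally $[05]$ gives $\beta_5=0$. So $S=\alpha_0T$.

In each case the dimension is at most $d_g$.

(3) If $S\in N\cap P_1$, all the $\beta_a$ vanish. For $g=3,4$ the equations then make all the $\alpha_a$ equal. Since $2g-1-c_g=1$ in both cases, (3) follows. ∎

From now on we extend the scalars of $N$, $P_1$ and $P_2$ to $k$.

## 4. A linear family inside the supersingular locus

**Proposition 5.** *There is a regular closed subscheme $\Sigma\subset\operatorname{Spec}R$, with tangent space $N$ at the closed point, over which all geometric fibres of the universal deformation are supersingular.*

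*Proof.* Let $\tilde N_1,\dots,\tilde N_r$ be a basis of $\tilde N$, with reductions $N_1,\dots,N_r$. Apply (F4) to
$$A=k[[\lambda_1,\dots,\lambda_r]],\qquad S=\sum_j[\lambda_j]\tilde N_j.$$
Over the dual numbers $k[\varepsilon]$ we have $[x\varepsilon]+[y\varepsilon]=[(x+y)\varepsilon]$ and $[x\varepsilon]\cdot(y_0,y_1,\dots)=[xy_0\varepsilon]$. So the classifying map $R\to A$ sends $\tau$ to $\sum\lambda_jN_j$ modulo terms of degree at least two. It is therefore surjective, and it defines a regular closed subscheme $\Sigma$ with tangent space $N$.

At a geometric point $A\to\Omega$, put
$$M_a=(\tilde V_a\oplus\tilde V_a^\sigma)\otimes_{\mathcal O}W(\Omega).$$
Since $\sigma^2=1$ on $\mathcal O$, formula (1) shows that $M_a$ is stable under $F$. The term involving $S$ vanishes on $M_a/M_{a+1}$, where $F$ acts by
$$(\tilde v_a,0)\mapsto(0,\tilde v_a^\sigma)\mapsto-p(\tilde v_a,0).$$
Each graded piece has slope $1/2$, and hence so does the whole module. ∎

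Put $c=c_g$. The ideal of $\Sigma$ is generated by the components of a vector of power series
$$f=(f_1,\dots,f_c)=\ell(\tau)+q(\tau)+\cdots,\tag{3}$$
where $\ell:\operatorname{Sym}_g(k)\to k^c$ is linear with kernel $N$, and $q$ is quadratic.

## 5. The period matrix near a chain of elliptic curves

Let $C$ be a stable curve of compact type whose components of positive genus are copies $E_1,\dots,E_g$ of $E$. Its Jacobian is $E^g$. Its universal deformation ring $B$ is a power series ring in $3g-3$ variables. Each node has a local equation $xy=t$, and these *smoothing parameters* $t$ are part of a regular system of parameters of $B$. We write $\tau$ for the period matrix of the Jacobian over $B$.

**Lemma 6.** *The entry $\tau_{ij}$ is divisible by the product of the smoothing parameters of the nodes separating $E_i$ from $E_j$. If $E_i$ and $E_j$ meet at a node with parameter $t$, then $\tau_{ij}/t$ is a unit.*

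*Proof.* Let $t$ belong to a node separating $E_i$ from $E_j$. Over $B/(t)$ the Jacobian is the product of the Jacobians of the two sides. So the involution of $E^g$ that is $+1$ on one side and $-1$ on the other lifts to $B/(t)$. It sends $\tau_{ij}$ to $-\tau_{ij}$, and therefore $t\mid\tau_{ij}$. The smoothing parameters are pairwise nonassociate primes, which proves the first assertion.

For the second, suppose first that $g=2$. The Torelli map $\mathcal M_2^{ct}\to\mathcal A_2$ is an isomorphism. Indeed, it is a map of smooth stacks that is bijective on geometric points and their automorphism groups, and it is étale on $\mathcal M_2$, so Zariski's main theorem applies. Hence $B=R$ and $\tau_{12}\notin\mathfrak m_B^2$. So $\tau_{12}/t$ is a unit.

In general, set all the other smoothing parameters equal to zero. The family then contains a deformation of $E_i\cup E_j$, whose period matrix is the corresponding block of $\tau$. The assertion follows by pullback from genus $2$. ∎

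For $z_1,\dots,z_{g-2}\in E\setminus\{0\}$, define the chain $C(z_1,\dots,z_{g-2})$ as follows. Glue $0\in E_1$ to $0\in E_2$, and glue $z_i\in E_{i+1}$ to $0\in E_{i+2}$. By Lemma 6, we may use $t_i=\tau_{i,i+1}$ as its smoothing parameters, and $\tau_{i,i+2}/(t_it_{i+1})$ lies in $B$.

**Lemma 7.** *For the genus $3$ chain $C(z)$, let $\phi(z)\in k$ be the value of $\tau_{13}/(\tau_{12}\tau_{23})$ at the closed point. Then $\phi$ is a regular function on $E\setminus\{0\}$ with a double pole at $0$. In particular, it is nonconstant and takes every value in $k$.*

*Proof.* Let $Z=E$, and let $Y\to Z$ be the blow-up of $E\times Z$ at $(0,0)$. The strict transforms of $\{0\}\times Z$ and of the diagonal are disjoint sections $q_1,q_3$. Attach constant curves $E_1,E_3$ along them. This gives a stable family over $Z$ with constant Jacobian $E^3$. The fibre at $z\neq0$ is $C(z)$. The fibre at $0$ is a rational curve with three elliptic tails $E_1,E_2,E_3$.

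For $i=1,3$, let $x_i$ be an étale-local equation for the boundary branch of $\mathcal M_3^{ct}$ given by the node on $E_i$. The conormal bundle of this branch pulls back to
$$L_i\cong q_i^*\omega_{Y/Z}\cong\mathcal O_Z([0]).$$

After adding a level structure, the $\tau_{ij}$ are functions on the formal completion of $\mathcal M_3^{ct}$ along the Torelli fibre over $E^3$, and $Z$ maps to this fibre. The divisibilities of Lemma 6 hold on that completion, since they can be checked in complete local rings. Therefore
$$\tau_{12}/x_1,\qquad\tau_{23}/x_3,\qquad\tau_{13}/(x_1x_3)$$
restrict on $Z$ to the local expressions of regular sections $r_{12},r_{23},r_{13}$ of $L_1$, $L_3$ and $L_1\otimes L_3$. We have $\phi=r_{13}/(r_{12}r_{23})$.

By Lemma 6, $r_{12}$ and $r_{23}$ have no zeros away from $0$. As $\deg L_i=1$, each has a simple zero at $0$.

At the fibre over $0$, let $x_2$ be the smoothing parameter of the node on $E_2$. Lemma 6 gives $\tau_{ij}=x_ix_j\gamma_{ij}$ for $i\ne j$. Locally $r_{12}$ is the restriction of $x_2\gamma_{12}$. It has a simple zero at $0$, and $x_2$ vanishes there, so $\gamma_{12}$ is a unit. This fibre has an automorphism exchanging $E_2$ and $E_3$, so $\gamma_{13}$ is also a unit. Hence $r_{13}(0)\ne0$, and $\phi$ has a double pole at $0$. ∎

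**Proposition 8.** *The deformation ring of $C(z_1,\dots,z_{g-2})$ is*
$$B=k[[\tau_{11},\dots,\tau_{gg},\ t_1,\dots,t_{g-1},\ w_1,\dots,w_{g-2}]],\qquad t_i=\tau_{i,i+1},$$
*where $w_i$ lifts a local parameter of $E$ at $z_i$. Let $I$ be the ideal generated by all the $\tau_{ii}$ and $t_i$, and let $\phi_i(w_i)$ be the Taylor series of $\phi$ at $z_i$. Then*
$$\tau_{ij}\in(t_it_{i+1}\cdots t_{j-1})\quad(i<j),\qquad\frac{\tau_{i,i+2}}{t_it_{i+1}}\equiv\phi_i(w_i)\pmod I.$$

*Proof.* The ring $B/(t_1,\dots,t_{g-1})$ parametrizes deformations of the pointed components. There $\tau_{ii}$ is the deformation parameter of the elliptic curve $E_i$, by (F4) in dimension $1$. So $B/I$ parametrizes the motion of the points $z_i$ on the fixed curve $E$. This gives the coordinates. The divisibility is Lemma 6.

For the congruence, set $t_j=0$ for $j\ne i,i+1$. The ratio is then pulled back from the deformation ring of the subchain $E_i\cup E_{i+1}\cup E_{i+2}$. Modulo $I$, this subchain is the completion at $z_i$ of the family over $Z$ in Lemma 7. On that family the ratio is $r_{13}/(r_{12}r_{23})=\phi$. ∎

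## 6. Proof of Theorem 1

Let $3\le g\le 8$, and take $T$ as in Proposition 4.

**Choice of the chain.** By Proposition 4(2), $\ell$ maps $P_2$ onto $k^c$. Choose $X\in P_2$ with
$$\ell(X)=-q(T).$$
By Lemma 7, we can choose $z_i\in E\setminus\{0\}$ with
$$T_{i,i+1}T_{i+1,i+2}\,\phi(z_i)=X_{i,i+2}\qquad(1\le i\le g-2).$$
Let $B$ be the deformation ring of $C(z_1,\dots,z_{g-2})$.

**Rescaling.** Introduce variables $s$ and $u_{ij}$ for $0\le j-i\le1$. Put $B'=k[[s,u_{ij},w_1,\dots,w_{g-2}]]$, a ring of dimension $3g-2$. Define $B\to B'$ by
$$w_i\mapsto w_i,\qquad\tau_{ij}\mapsto sT_{ij}+s^2(X_{ij}+u_{ij})\quad(0\le j-i\le1).\tag{4}$$
Each $t_i$ becomes $s$ times a unit.

Let $U$ be the symmetric pentadiagonal matrix with $U_{ij}=u_{ij}$ for $0\le j-i\le1$, and
$$U_{i,i+2}=T_{i,i+1}T_{i+1,i+2}\bigl(\phi_i(w_i)-\phi(z_i)\bigr).$$
Proposition 8 gives, for the whole matrix,
$$\tau\equiv sT+s^2(X+U)\pmod{s^3}.\tag{5}$$
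Substitute this in (3). Since $\ell(T)=0$ and $\ell(X)+q(T)=0$, we obtain
$$f=s^2G,\qquad G=(G_1,\dots,G_c)\equiv\ell(U)\pmod s.$$

**Existence.** Since $\phi$ is nonconstant, $U_{i,i+2}$ is a nonzero power series in $w_i$ without constant term. So the $3g-3$ entries $U_{ij}$ with $0\le j-i\le2$ form a system of parameters of $B'/(s)$. The components of $\ell(U)$ are $c$ linearly independent combinations of these entries. Hence $G_1,\dots,G_c,s$ is part of a system of parameters of the regular local ring $B'$, and so is a regular sequence.

Let $\mathfrak q$ be a minimal prime over $(G_1,\dots,G_c)$. It has height $c$ and does not contain $s$. Its inverse image $\mathfrak p\subset B$ contains $f_1,\dots,f_c$ and none of the $t_i$. The curve over the residue field of $\mathfrak p$ is therefore smooth, and it is supersingular by Proposition 5. So the supersingular locus of $\mathcal M_g$ is a nonempty closed subset, and it has a $k$-point.

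**The $a$-number.** By (5), the minor of $\tau$ with rows $2,\dots,g$ and columns $1,\dots,g-1$ is $s^{g-1}$ times a unit. Hence the $a$-number at $\mathfrak p$ is at most $1$. By supersingularity it equals $1$.

**The dimension.** Let $B''$ be the quotient of $B[s,u_{ij}]$ by the relations expressing the $\tau_{ij}$ as in (4). Then $B'$ is the completion of $B''$ at a maximal ideal, and $B''[1/s]=B[s,1/s]$. So $B_{\mathfrak p}\to B'_{\mathfrak q}$ is faithfully flat. It follows that $\operatorname{ht}\mathfrak p\le c$ and that $f_1,\dots,f_c$ is a regular sequence in $B_{\mathfrak p}$. Thus $\mathfrak p$ has height $c$ and is minimal over $(f)$.

The morphism $\operatorname{Spec}R\to\mathcal A_g$ is regular. By (F3), the supersingular locus of $\operatorname{Spec}R$ is regular of codimension $c$ at the image of $\mathfrak p$. It contains $\Sigma$, which also has codimension $c$, so the two agree near that point.

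Hence $\mathfrak p$ is a generic point of the supersingular locus of $\operatorname{Spec}B$. Since $\operatorname{Spec}B\to\mathcal M_g^{ct}$ is flat, the image of $\mathfrak p$ is a generic point of the supersingular locus, of codimension $c$. It lies in $\mathcal M_g$. The corresponding component has dimension $3g-3-c=d_g$. ∎

## 7. Proof of Theorem 2

We add a level structure, so that the moduli spaces are smooth varieties. Let $J:\mathcal M_g^{ct}\to\mathcal A_g$ be the Torelli map. Since $\mathcal A_g$ is smooth, (F1) shows that every component of $J^{-1}(\mathcal W_\xi)$ has codimension at most $c(\xi)$.

**The case $g\le8$.** Let $Y_*\subset\mathcal M_g$ be the supersingular component of codimension $c_g$ given by Theorem 1. Choose a component $Y$ of $J^{-1}(\mathcal W_\xi)\cap\mathcal M_g$ containing $Y_*$. Let $\xi'$ be its generic Newton polygon, which lies on or above $\xi$.

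If $\xi'$ is not supersingular, (F2) gives an irreducible divisor in $Y$ that contains $Y_*$ and has a strictly higher generic polygon. Repeat this until the generic polygon is supersingular. The last subvariety is $Y_*$, because $Y_*$ is a component of the supersingular locus.

This takes $c_g-\operatorname{codim}Y$ steps, and each step raises $c(\cdot)$ by at least one. Therefore $c_g-\operatorname{codim}Y\le c_g-c(\xi')$, and so
$$c(\xi)\le c(\xi')\le\operatorname{codim}Y\le c(\xi).$$
Hence $\xi'=\xi$ and $\operatorname{codim}Y=c(\xi)$.

**The case $g>8$.** It suffices to show that the conclusion passes from $\xi$ in genus $g$ to $\xi^+=\xi\oplus\mathrm{ord}$ in genus $g+1$. This step is due to Pries [P1, Theorem 6.4], and we recall a proof.

Let $Y$ be a component of the $\xi$-stratum of $\mathcal M_g$ of dimension $3g-3-c(\xi)$. Attach an ordinary elliptic curve to a general member of $Y$. Near the resulting point of $\mathcal M_{g+1}^{ct}$, the locus $J^{-1}(\mathcal W_{\xi^+})$ has polygon exactly $\xi^+$. Its components have dimension at least $3g-c(\xi)$.

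Its singular members near this point consist of a curve in $Y$, a point on that curve, and an ordinary elliptic curve. They form a set of dimension $\dim Y+2=3g-1-c(\xi)$. So no component lies in the boundary. As the boundary is a Cartier divisor, each component through the point has dimension exactly $3g-c(\xi)=3g-c(\xi^+)$. ∎

## 8. Proof of Theorem 3

Let $g=3$ or $4$, and take all the $z_i$ to be points of order two. The maps $-1$ on the components fix the nodes, so they define an involution $\iota$ of the chain. It induces $-1$ on $E^g$, and so its action on $B$ fixes every $\tau_{ij}$. On $B/I$ it acts by $z\mapsto-z$ on each moving point.

Replace $w_i$ by $(w_i-\iota w_i)/2$. Then $\iota$ extends to an involution of the family over
$$B^h=B/(w_1,\dots,w_{g-2})=k[[\tau_{ii},t_i]].$$
By rigidity it acts as $-1$ on the Jacobian. So the smooth fibres of this family are hyperelliptic.

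By Proposition 8, the period matrix over $B^h$ is the generic symmetric tridiagonal matrix, up to terms of degree at least two. By Proposition 4(3), $\ell|_{P_1}$ is surjective with kernel $kT$. The formal implicit function theorem gives
$$B^h/(f)\cong k[[s]],\qquad\tau\equiv sT\pmod{s^2}.$$
No $t_i$ vanishes in this ring. The generic fibre is therefore smooth, hyperelliptic and supersingular. The special fibre is a singular stable curve, so the family is not isotrivial. This proves the first assertion, and also recovers the genus $3$ case studied in [O1].

For the second assertion, let $2\le g\le9$ and write $g-1=g_1+g_2$ with $0\le g_i\le4$. Choose smooth supersingular curves $C_i:y^2=F_i(x)$ of genus $g_i$, with $\deg F_i=2g_i+2$. They exist by the above and by the classical cases $g_i\le2$. After a change of coordinate on one of them, $F_1$ and $F_2$ are coprime.

We now use the Mumford–Dalalian splitting, as in [DG, §§6, 9] (see [Mu, §7]). The curve $C_1\times_{\mathbb P^1}C_2$ is a connected étale double cover of the genus $g$ curve $y^2=F_1F_2$, and its Prym variety is $\operatorname{Jac}(C_1)\times\operatorname{Jac}(C_2)$. This product is supersingular. ∎
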